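# Fractional Sine-Gordon Dynamics on a Long-Range Lattice at Positive Temperature

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the continuum limit of a periodic Frenkel-Kontorova chain with coupling $|j-m|^{-s}$, $s>1$, when all phonon modes are thermally excited. The evolution is Hamiltonian, and the substrate potential is any smooth periodic function.

At zero temperature we prove convergence to the wave equations proposed by Laskin and Zaslavsky, with critical exponent $s=3$. At fixed temperature $T>0$ a second critical exponent, $s=2$, appears. For $s<2$ the limit is a deterministic fractional equation with a Debye-Waller factor. For $s\ge2$ the substrate drops out of the limit.

The main result concerns $s=2$. If the substrate of a chain of $N$ particles is strengthened by a factor of order $N^{T/2\pi^2}$, the trajectories converge at an algebraic rate to a solution of a Wick-ordered sine-Hilbert equation. The limit depends only on the first harmonic of the substrate and preserves the Gibbs measure. This holds for all $T<\pi^2$, the whole range in which the renormalized force has finite variance.

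*PACS numbers:* 05.45.-a, 05.20.-y, 63.20.Ry

## 1. Introduction

The Frenkel-Kontorova chain describes dislocations, adsorbed layers and Josephson arrays [1]. Laskin and Zaslavsky [2] considered it with a power-law interaction. By expanding the dispersion relation at small wave numbers they obtained the fractional sine-Gordon equation for $2<s<3$, the sine-Hilbert equation for $s=2$, and the ordinary sine-Gordon equation for $s>3$. Tarasov [3] extended this formal procedure to other couplings.

Rigorous work has concentrated on Schrödinger lattices. Kirkpatrick, Lenzmann and Staffilani [4] proved weak convergence to the fractional equation, and Hong and Yang [5] proved strong convergence. See [6] for recent long-time estimates. These theorems assume data bounded in a Sobolev space of positive order. A chain at fixed temperature has energy $T$ in every mode, up to the edge of the Brillouin zone, and does not meet this assumption.

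Thermal data are well understood for the ordinary 1D sine-Gordon equation, where the displacement is a continuous function [7]. At $s=2$ the displacement is a logarithmically correlated distribution. The equilibrium theory is then the boundary sine-Gordon model, whose scaling is familiar in physics [8] and whose measure was constructed in [9]. The random force is an imaginary multiplicative chaos [10]. We know of no earlier construction of the Hamiltonian dynamics of this model, or derivation of it from the chain.

The closest dynamical results concern the 2D sine-Gordon model, whose chaos has finite variance for $\beta^2<4\pi$. For the parabolic equation, Hairer and Shen [11] showed that the sine arises from general periodic nonlinearities. For the stochastic damped wave equation, Oh, Robert, Sosoe and Wang [12] reached $\beta^2<2\pi$, and Zine [13] reached about $2.046\pi$ using dispersive smoothing of the chaos. Lattice approximations of this equation are studied in [14], and universality for polynomial wave equations in [15].

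Our goal is to find the continuum limit of the thermal chain. At $s=2$ the quantity $T/2\pi^2$ plays the role of $\beta^2/8\pi$, and the power counting of [12] stops at $T=\pi^2/2$. We cover the entire finite-variance range $T<\pi^2$, for the lattice itself and for a general substrate.

We use Bourgain's invariant measure and random operator ideas [16], the smoothing mechanism of [13], and Young integration [17], which was applied to dispersive equations in [18]. Two further steps give the full range. The nonlinear motion is compared with free waves restarted at a time step adapted to each triple of frequencies. Different cutoffs are then joined by a path of Hamiltonians, so that only a linearized equation has to be controlled.

Sec. 2 treats all $s>1$ in the scaling of [2] by an elementary argument. Sec. 3 states the main theorem and estimates the thermal force. Sec. 4 controls the linearized propagator, and Sec. 5 completes the proof. The Appendix collects properties of the dispersion relation and the phonon covariance.

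## 2. Classical lattice dynamics with thermal phonons

Set the mass and the interaction constant equal to one. For odd $N$, consider $N$-periodic solutions of

$$\ddot u_j+\sum_{m\ne j}\frac{u_j-u_m}{|j-m|^s}+\varepsilon U'(u_j)=0,\qquad U(y)=\sum_{n\neq0}\hat U_ne^{iny},\tag{1}$$

where $U$ is real and smooth. The interaction has symbol $\mathcal V(\kappa)=2\sum_{m\ge1}m^{-s}(1-\cos m\kappa)$.

Choose $\mu_N>0$ with $\mu_N/\mathcal V(2\pi/N)\to1$. Put $x=2\pi j/N$, multiply time by $\mu_N^{1/2}$, and write $\varepsilon=\mu_N\lambda_N$. Then Eq. (1) becomes

$$\ddot u+\omega^2u+\lambda_NU'(u)=0,\qquad \omega_k^2=\mathcal V(2\pi k/N)/\mu_N .\tag{2}$$

Here $\omega$ is a Fourier multiplier on the $N$-point circle $\mathbb T_N$, with frequencies $|k|<N/2$. Integrals over $\mathbb T_N$, and over the circle $\mathbb T_\infty$, are averages. Products are taken on the lattice. To compare different $N$, we identify a lattice function with its trigonometric interpolant, which has the same $L^2$ norm.

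With $\alpha=\min(s-1,2)$, Appendix 7.1 gives

$$\omega_k^2\to|k|^\alpha,\qquad \omega_k^2\ge c_{\alpha'}|k|^{\alpha'}\quad(0<\alpha'<\alpha).\tag{3}$$

We write $|D|^\alpha$ for the multiplier $|k|^\alpha$, which is minus the Riesz derivative.

Let $g_k,g_k'$, $k\ge1$, be independent standard complex Gaussians, and extend them to $k<0$ by conjugation. The equilibrium phonon field of the harmonic chain is

$$\Psi_N=\sqrt{\theta_N}\sum_{0<|k|<N/2}\frac{g_k\cos\omega_kt+g_k'\sin\omega_kt}{\omega_k}\,e^{ikx},\qquad\theta_N=\frac{T}{N\mu_N}.\tag{4}$$

Its variance is $\sigma_N^2=\theta_N\sum\omega_k^{-2}$. For fixed $T>0$,

$$\sigma_N^2\to\frac T{2\pi}\int_{-\pi}^{\pi}\frac{d\kappa}{\mathcal V(\kappa)},\tag{5}$$

and this limit is finite exactly when $s<2$.

**Theorem 1.** *Let $s>1$ and $\lambda_N=1$. Allow $T\ge0$ to depend on $N$, and suppose $\sigma_N\to\sigma\in[0,\infty]$. Let $u_N$ solve Eq. (2), the Cauchy data of $u_N-\Psi_N$ being the Fourier truncations of real functions $\phi_0,\phi_1\in L^2$. Then $u_N-\Psi_N\to\phi$ in probability in $C([-t_0,t_0];L^2)$ for every $t_0$, where $\phi$ has data $\phi_0,\phi_1$ and is determined as follows.*

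*(a) If $s\le2$, or if $\sigma\in\{0,\infty\}$, then*

$$\ddot\phi+|D|^\alpha\phi+U_\sigma'(\phi)=0,\qquad U_\sigma(y)=\sum_{n\ne0}e^{-n^2\sigma^2/2}\hat U_ne^{iny}.\tag{6}$$

*(b) If $s>2$ and $0<\sigma<\infty$, then $\Psi_N$ converges to a random free wave $\Psi_\infty$ with values in $L^2$, and $\ddot\phi+|D|^\alpha\phi+U'(\Psi_\infty+\phi)=0$.*

*Proof.* In case (b), $\theta_N$ converges, and Eq. (3) with $\alpha'>1$ gives $\Psi_N(t)\to\Psi_\infty(t)$ in $L^2$ almost surely. In both cases the nonlinearity is bounded and Lipschitz, so the limit equation has a unique global mild solution in $L^2$. Let $\phi_N$ be its Fourier truncation.

By Gronwall's inequality, it suffices to show that $\phi_N$ satisfies the Duhamel equation for $u_N-\Psi_N$ up to a vanishing error. The symbol $\sin(t\omega_k)/\omega_k$ converges for each $k$ and is $O(|k|^{-\alpha'/2})$. Thus the high modes of the Duhamel integral are uniformly small. By bounded convergence, it remains to identify the limit of each Fourier coefficient of $U'(\Psi_N+\phi_N)$ at a fixed time.

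If lattice functions $f_N$ converge to $f$ in $L^2$ and $H$ is Lipschitz, then the lattice Fourier coefficients of $H(f_N)$ converge to those of $H(f)$. To see this, approximate $f$ by a fixed trigonometric polynomial and use Riemann sums. This proves (b).

For (a), let $C_N(x)$ be the equal-time covariance of $\Psi_N$. The mean of $\int e^{-ikx+in(\phi_N+\Psi_N)}dx$ tends to $e^{-n^2\sigma^2/2}\int e^{-ikx+in\phi}dx$. Its variance is at most

$$\int\big|e^{-n^2(\sigma_N^2-C_N(x))}-e^{-n^2\sigma_N^2}\big|\,dx .$$

This tends to zero if $\sigma_N^2-C_N\to\sigma^2$ in measure, which is clear for $\sigma=0$. For $s\le2$ we have $\sum\omega_k^{-2}\to\infty$, so

$$\|C_N/\sigma_N^2\|_2^2=\sum\omega_k^{-4}\Big/\Big(\sum\omega_k^{-2}\Big)^2\to0 .$$

For $s>2$ and $\sigma=\infty$ we have $\theta_N\to\infty$ and $\sigma_N^2-C_N(x)\ge2\theta_N\omega_1^{-2}(1-\cos x)$. Summing over $n$ finishes the proof. ∎

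At $T=0$ this justifies the classical long-wave equations of [2] on a ring. At fixed $T>0$, Eqs. (5) and (6) show that the substrate survives in this scaling only for $s<2$. We now show how a nonlinear limit is recovered at $s=2$.

## 3. Lattice dynamics with inverse-square interaction

### 3.1 Renormalized sine-Hilbert equation

From now on $s=2$, $T$ is fixed, and $\mu_N=2\pi^2/N$. By Appendix 7.1,

$$\omega_k^2=|k|\Big(1-\frac{|k|}N\Big),\qquad\theta_N=\theta=\frac T{2\pi^2},\qquad\sigma_N^2=2\theta\sum_{k=1}^{N-1}\frac1k .\tag{7}$$

We also allow $N=\infty$, with $\omega_k^2=|k|$. To thermalize the center of mass, put

$$\Phi_N=\zeta+\sqrt\theta\,g_0t+\Psi_N ,$$

where $\zeta$ is uniform on $[0,2\pi)$ and $g_0$ is a standard real Gaussian. They are independent of each other and of $\Psi_N$.

The letters $K,L,M,J,\ell$ denote powers of two that are at least 1. Let $P_L$ project onto $|k|<L$. Put $Q_L=P_L-P_{L/2}$, with $Q_1=P_1$, and let $q_L$ be the variance of $P_L\Psi_N$. For given $t_0$, set

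$$\|w\|_*=\sup_{|t|\le t_0}\big(\|w(t)\|_{H^{1/4}}+\|\dot w(t)\|_{H^{-1/4}}\big).$$

**Theorem 2.** *Let $0<T<\pi^2$ and $\lambda_N=e^{\sigma_N^2/2}\asymp N^\theta$. Let $u_N$ solve Eq. (2) with the Cauchy data of $\Phi_N$. There is a process $u$, defined for all times and having the Cauchy data of $\Phi_\infty$, with the following properties.*

*(i) There is $c>0$ such that, for all $t_0$ and $p$,*

$$\mathbb P\Big(\|(u_N-\Phi_N)-(u-\Phi_\infty)\|_*>N^{-c}\Big)\le C_{t_0,p}(\log N)^{-p}.\tag{8}$$

*In particular, $u_N\to u$ in probability in $C([-t_0,t_0];H^{-r})$ for every $r>0$.*

*(ii) The limit $:\!e^{iu(t)}\!:\;=\lim_Le^{q_L/2}e^{iP_Lu(t)}$ exists in $L^p(\mathbb P;H^{-1})$, uniformly in $t$, for all finite $p$. In the sense of distributions,*

$$\ddot u+|D|u+2\,\mathrm{Re}\big(i\hat U_1:\!e^{iu}\!:\big)=0 .\tag{9}$$

*The process $u$ is the almost sure limit of the dyadic Galerkin approximations of Eq. (9). It depends on $U$ only through $\hat U_1$.*

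*(iii) Weight $\mathbb P$ by the Gibbs density $Z^{-1}\exp\big(-2\theta^{-1}\mathrm{Re}\,\hat U_1\int:\!e^{i\Phi_\infty(0)}\!:dx\big)$. Then the law of $(u(t),\dot u(t))$, modulo $u\mapsto u+2\pi$, does not depend on $t$.*

For $U=-U_0\cos y$, Eq. (9) is the sine-Hilbert equation $\ddot u+|D|u+U_0:\!\sin u\!:\;=0$.

Convergence in probability persists under laws whose densities with respect to $\mathbb P$ are uniformly integrable. This includes the exact Gibbs states of the chain, by Lemma 1 below. It also includes square-summable shifts of the Gaussians, which superpose a wave of finite energy on the thermal field.

The temperature range in (ii) cannot be enlarged. Indeed, Fatou's lemma gives

$$\liminf_L\ \mathbb E\Big|\int e^{q_L/2+iP_L\Phi_\infty(0)}dx\Big|^2\ge\int|2\sin(x/2)|^{-2\theta}dx ,$$

and the right side is infinite for $T\ge\pi^2$.

### 3.2 Lattice Hamiltonians with a cutoff

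Assume $0<\theta<1/2$ and write $\Phi=\Phi_N$. For each harmonic $n\neq0$ define

$$\Theta_L(u)=\exp\Big(inP_Lu+\frac{n^2q_L}2-\frac{(n^2-1)\sigma_N^2}2\Big),\qquad D_L=\Theta_L-\Theta_{L/2},\tag{10}$$

with $\Theta_{1/2}=0$. For $N=\infty$, the last term in the exponent is omitted if $|n|=1$, and $\Theta_L=0$ otherwise. Since $q_L\le\sigma_N^2$ and $q_L\le2\theta\log L+C$, we have $|\Theta_L|\le e^{q_L/2}\lesssim L^\theta$.

Implicit constants may depend on $\theta,U,t_0$ and the moment $p$. They never depend on $N$ or on a cutoff. They grow at most polynomially in $n$, so the estimates can be summed against $\hat U_n$. We write $\|\cdot\|_{(p)}$ for the norm of $L^p(\mathbb P)$.

Define the periodic function $W_L$ by $W_L(P_Lu)=\sum_n\hat U_n\Theta_L(u)$. Each of its derivatives is $O(L^\theta)$, and $W_L=\lambda_NU$ for $L>N/2$. Put $F_L(u)=P_LW_L'(P_Lu)$. For $\ell\ge2$ and $a\in[0,1]$, consider

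$$\ddot u+\omega^2u+F(u)=0,\qquad F=(1-a)F_{\ell/2}+aF_\ell ,\tag{11}$$

with the Cauchy data of $\Phi$. The force is bounded and involves finitely many modes, so solutions are global. Denote the solution for $a=1$ by $u_{N,\ell}$. It equals $u_N$ when $\ell>N/2$. The functions $u_{\infty,\ell}$ are the Galerkin approximations in Theorem 2.

**Lemma 1.** *The Gibbs densities of Eq. (11) with respect to $\mathbb P$, and their reciprocals, are uniformly bounded in every $L^p(\mathbb P)$, $p<\infty$. If $X$ is a measurable function of the state $z=(u,\dot u)$ that is unchanged by $u\mapsto u+2\pi$, then*

$$\|X(z(t))\|_{(p)}\lesssim\|X(z(0))\|_{(4p)}\quad\text{uniformly in }t,\ell,a.\tag{12}$$

*Proof.* The variables $\mathcal U_L=\int W_L(P_L\Phi(0))dx$ form a martingale, and $\mathcal U_1$ is bounded. As a function of the Gaussians in the shell $L/2\le|k|<L$, the variable $\mathcal U_L$ has Lipschitz constant $O(L^{\theta-1/2})$. These constants are square summable. Gaussian concentration, applied shell by shell, gives $\mathbb Ee^{y\mathcal U_L}\le e^{C(1+y^2)}$ for all real $y$. This bounds all moments of $G$ and $G^{-1}$, where

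$$G=Z^{-1}\exp\big(-[(1-a)\mathcal U_{\ell/2}+a\,\mathcal U_\ell]/\theta\big).$$

The modes $|k|<\ell$ form a finite Hamiltonian system, and the other modes are free. By Liouville's theorem, $G\,d\mathbb P$ defines an invariant law. For $X\ge0$, two applications of Cauchy-Schwarz give

$$\mathbb EX(z(t))\lesssim\big(\mathbb E\,GX(z(t))^2\big)^{1/2}=\big(\mathbb E\,GX(z(0))^2\big)^{1/2}\lesssim\|X(z(0))\|_{(4)} .$$

Apply this to $|X|^p$. ∎

### 3.3 Fluctuations of the substrate force

Fix numbers $\vartheta$ and $\beta$ with $\max(\theta,3/8)<\vartheta<\beta<1/2$. The covariance $\Gamma_L(t,x)$ of $Q_L\Phi$, $L\ge2$, satisfies for $|t|\le1$

$$\|\Gamma_L(t)\|_\infty\lesssim(1+|t|L^{1/2})^{-1/2},\qquad\|\Gamma_L(t)\|_1\lesssim\frac{\log L}{L}(1+|t|L^{1/2})^{1/2}.\tag{13}$$

These bounds are proved in Appendix 7.2. They imply that averaging in time reduces the force.

**Lemma 2.** *For deterministic functions $f(x)$ and $\varphi(t,x)$,*

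$$\Big\|\int fD_L(\Phi(0))\,dx\Big\|_{(p)}\lesssim L^{\theta-1/2}\|f\|_2,\tag{14}$$

$$\Big\|\int_0^1\!\!\int\varphi D_L(\Phi)\,dx\,dt\Big\|_{(p)}\lesssim L^{\vartheta-3/4}\|\varphi\|_{L^2_{t,x}}.\tag{15}$$

*Proof.* We use Pisier's inequality [19]: a smooth Hilbert-space-valued function $X$ of a standard Gaussian vector obeys $\|X-\mathbb EX\|_{(p)}\le C_p\big\||\nabla X|\big\|_{(p)}$. Here $|\cdot|$ is the Hilbert-Schmidt norm.

The case $L=1$ is trivial. For $M\ge2$ put

$$\xi_M=\exp\big(inQ_M\Phi+n^2(q_M-q_{M/2})/2\big).$$

These fields are independent and have mean one, and $D_L=(\xi_L-1)\Theta_{L/2}$. Pisier's inequality in the shell $L$ gives Eq. (14).

For Eq. (15), substitute $\Theta_{L/2}=\Theta_1+\sum_{2\le M\le L/2}(\xi_M-1)\Theta_{M/2}$, and repeat this twice more. This expresses $D_L$ as a sum of $O(\log^3L)$ terms

$$(\xi_{L_1}-1)\cdots(\xi_{L_m}-1)\,\Theta_{L'},\qquad L=L_1>\dots>L_m\ge2 .$$

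In each term, either $m=4$ and $L'=L_4/2$, or $m\le3$ and $L'=1$.

Let $X$ be the integral of one term against $\varphi$. It has mean zero in each of the $m$ shells separately. Successive applications of Pisier's inequality therefore give $\|X\|_{(p)}\lesssim\big\||\nabla_1\cdots\nabla_mX|\big\|_{(p)}$.

Put $H=\varphi\,\xi_{L_1}\cdots\xi_{L_m}\Theta_{L'}$. Then, with $y=(t,x)$,

$$|\nabla_1\cdots\nabla_mX|^2=n^{2m}\iint H(y)\overline{H(y')}\prod_{j=1}^m\Gamma_{L_j}(y-y')\,dy\,dy' .$$

The total variance $q$ of the shells in $H$ is at most $\sigma_N^2$, and also at most $q_{L'}+C$. Hence $|H|\le e^{q/2}|\varphi|\lesssim(L')^\theta|\varphi|$. By the convolution inequality, the double integral is deterministically bounded by

$$C(L')^{2\theta}\|\varphi\|_2^2\,\Big\|\prod_j\Gamma_{L_j}\Big\|_{L^1([-1,1]\times\mathbb T_N)} .$$

For $m\le3$, Eq. (13) bounds the last norm by $CL^{-3/4}\log L$. For $m=4$ it gives

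$$\frac{C\log L}L\int_0^1\frac{(1+tL^{1/2})^{1/2}}{(1+tL_4^{1/2})^{3/2}}\,dt\lesssim(LL_4)^{-3/4}\log^2L .$$

In both cases $\|X\|_{(p)}\lesssim L^{\max(\theta,3/8)-3/4}(\log L)\|\varphi\|_2$. Summing the terms proves Eq. (15). ∎

## 4. Propagator of the linearized lattice

Put $\Omega=(1+\omega^2)^{1/2}$. Uniformly in $N$, we have $\Omega_k\asymp\langle k\rangle^{1/2}$ and $|\Omega_{k+1}-\Omega_k|\lesssim\langle k\rangle^{-1/2}$. Frequencies are added modulo $N$, and $|k|$ is the distance to $N\mathbb Z$.

For real $w$, the amplitude $b=e^{it\Omega}(\Omega^{1/2}w+i\Omega^{-1/2}\dot w)$ satisfies

$$\dot b=ie^{it\Omega}\Omega^{-1/2}(\ddot w+\omega^2w+w),\qquad w=\Omega^{-1/2}\mathrm{Re}(e^{-it\Omega}b),\tag{16}$$

and $\|b\|_2\asymp\|w\|_{H^{1/4}}+\|\dot w\|_{H^{-1/4}}$. A potential $V$ and a force $f$ therefore act over a time interval $I$ through

$$A_V(I)=\int_Ie^{ie_1r\Omega}\Omega^{-1/2}V(r)\Omega^{-1/2}e^{ie_2r\Omega}dr,\qquad Y_f(I)=\int_Ie^{ir\Omega}\Omega^{-1/2}f(r)\,dr .$$

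Here $V(r)$ acts by multiplication and $e_1,e_2\in\{-1,0,1\}$. Operator norms are taken on $L^2$, and all estimates below hold for every choice of $e_1,e_2$. Note that $Y_V(I)=A_V(I)1$ when $(e_1,e_2)=(1,0)$.

### 4.1 Free waves

Put $\eta=(\beta-\vartheta)/3$. Let $J=J(L)$ be the least power of two with $J\ge8L^{1+\eta}$. For a state $z$, let $\psi$ solve $\ddot\psi+\omega^2\psi=0$ with data $z$. Define $R_L(z)$ as the least constant such that

$$\Big\|\int_Ie^{ie_1r\Omega}P_KD_L(\psi(r))P_Me^{ie_2r\Omega}dr\Big\|\le R_L(z)\,K^{1/2}|I|^{1/2}J^{\beta-3/4}\tag{17}$$

whenever $M\le K\le2J$ and $I\subset[0,1]$ has endpoints in $J^{-1}\mathbb Z$ and length $|I|\le M^{-1/2}$.

**Lemma 3.** *For thermal data, $\|R_L(z(0))\|_{(p)}\lesssim J^{-\eta}$. Moreover,*

$$\big\|\,\|(1-P_J)D_L(\Phi(0))\|_\infty\big\|_{(p)}\lesssim J^{-1}.\tag{18}$$

*Proof.* After removing unitary factors, we may measure the time in both exponentials from the left endpoint of $I$. Call this time $r'$. We may also replace $P_K$ by a multiplier $\chi$ that equals 1 for $|k|\le K$, vanishes for $|k|\ge2K$, and is linear in $|k|$ in between.

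The resulting operator maps $e^{imx}$, $|m|<M$, to $e^{imx}S_m(x)$, where

$$S_m(x)=\int_I\!\int D_L(\Phi(r,y))\varphi_m(r,x-y)\,dy\,dr,\qquad\hat\varphi_m(r,j)=\chi(j+m)e^{ir'(e_1\Omega_{j+m}+e_2\Omega_m)} .$$

Partial Fourier sums are contractions on $L^2$. Summation by parts in $m$ therefore bounds the operator norm by $\|S_{m_{\max}}\|_\infty+\sum_m\|S_{m+1}-S_m\|_\infty$.

We have $\|\varphi_m(r)\|_2\lesssim K^{1/2}$ and

$$\|\varphi_{m+1}(r)-\varphi_m(r)\|_2\lesssim K^{-1/2}+|I|\log(2K)+|I|K^{1/2}\langle m\rangle^{-1/2}.$$

The sum of these differences over $|m|<M$ is $O(K^{1/2}\log2K)$.

Each $S_m$ has frequencies at most $3K$. For such functions, $\|S\|_\infty\lesssim K^{1/p}\|S\|_p$ when $p$ is even, by Cauchy-Schwarz applied to the Fourier series of $S^{p/2}$. Using Eq. (15) at each $x$, we bound the $L^p(\mathbb P)$ norm of the left side of Eq. (17) by

$$CK^{1/2+1/p}\log(2K)\,|I|^{1/2}L^{\vartheta-3/4}.$$

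There are $O(J^3)$ choices of $(K,M,I)$, and $L^{\vartheta-3/4}\lesssim J^{\beta-3/4-2\eta}$. Taking $p$ large proves the first assertion.

For Eq. (18), regard $\Theta_L(\Phi(0))$ as a smooth function on the circle. For $i\ge1$, the Gaussian $\partial_x^iP_L\Phi$ has standard deviation $O(L^i)$. Thus $\|\partial_x^jD_L\|_2$ has moments $O(L^{\theta+j})$, and the absolute sum of the Fourier coefficients with $|k|\ge J$ has moments $O(L^{\theta+j}J^{1/2-j})$. Restriction to the lattice does not increase $|k|$. Choose $j$ large. ∎

### 4.2 Nonlinear waves

We now transfer the estimate to the actual motion.

**Proposition 4.** *There are $\gamma\in(1/2,1)$ and $\delta\in(0,1/2)$, depending only on $\theta$, with the following property. Put*

$$[V]=\max_{e_1,e_2}\ \sup_{I\subset[-t_0,t_0]}|I|^{-\gamma}\|A_V(I)\| .$$

*Then every solution of Eq. (11) with the data of $\Phi$ satisfies $\big\|[D_L(u)]\big\|_{(p)}\lesssim L^{-\delta}$.*

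*Proof.* Since Lemma 1 is uniform in time, it suffices to treat $[0,1]$. Define

$$R=1+\sup_L\ \max_{r_0\in J^{-1}\mathbb Z\cap[0,1]}R_L(z(r_0))+\sup_LJ^{1/2}\Big(\int_0^1\|(1-P_J)D_L(u)\|_\infty^2dr\Big)^{1/2}.$$

By Lemmas 1 and 3 with $p$ large, all moments of $R$ are bounded. Also put

$$\rho(I)=\sup_{I'\subset I}|I'|^{-1/2}\|Y_{F(u)}(I')\|_2 ,$$

which is finite because $F$ is bounded. We first prove that, for fixed $0<\delta_0<1/2-\beta$,

$$\|A_{D_L(u)}(I)\|\lesssim RL^{-\delta_0}\big(|I|^{1/2}+|I|\rho(I)\big).\tag{19}$$

*Step 1: restarting the free wave.* Fix $M\le K\le2J$. Let $\tau_0$ be the largest number $2^{-j}$ not exceeding $(K/(2JM))^{1/2}$. Then $J^{-1}\le\tau_0\le M^{-1/2}$.

Take a dyadic interval $I=[r_0,r_0+\tau]$ with $J^{-1}\le\tau\le\tau_0$. On $I$ write $u=\psi+v$, where $\psi$ is the free wave with data $z(r_0)$. Equation (16) and Gronwall's inequality give

$$\|v\|_{H^{1/4}}+\|\dot v\|_{H^{-1/4}}\lesssim E,\qquad E:=\rho(I)\tau^{1/2}.$$

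By interpolation, $\|v(r)-v(r')\|_2\lesssim E|r-r'|^{1/2}$. In particular, $\|v\|_2\lesssim E\tau^{1/2}$. Decompose

$$D_L(u)=D_L(\psi)+D_L(\psi)\big(e^{inP_Lv}-1\big)+\Theta_{L/2}(\psi)\big(e^{inP_Lv}-e^{inP_{L/2}v}\big).\tag{20}$$

The first term is controlled by Eq. (17). The third has $L^2$ norm $O(EL^{\theta-1/4})$.

*Step 2: the middle term.* For $|m|<M$, put $f=(e^{inP_Lv}-1)e^{imx+ie_2r\Omega_m}$. Since $\tau^{1/2}M^{1/4}\le1$, Step 1 gives $f(r_0)=0$ and

$$\|f(r)-f(r')\|_2\lesssim E|r-r'|^{1/2},\qquad\|f(r,\cdot+y)-f(r)\|_2\lesssim E|y|^{1/4}\quad(y\in\mathbb T_N).$$

On each nonempty dyadic shell $|k|\asymp M'$, some lattice shift $y\asymp1/M'$ satisfies $|e^{iky}-1|\gtrsim1$ throughout the shell. Hence $\|(1-P_{M'})f\|_2\lesssim E(M')^{-1/4}$.

For dyadic $h\in[J^{-1/2},\tau]$, define $f_h(r)=P_{h^{-2}}f(r_h)$. Here $r_h$ is the left endpoint of the dyadic interval of length $h$ containing $r$. Then $f_\tau=0$ and $\|f-f_h\|_2\lesssim Eh^{1/2}$.

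On each dyadic interval of length $h<\tau$, the function $f_h-f_{2h}$ is constant in time and has frequencies below $h^{-2}$. Apply Eq. (17) to it with $(K,M,e_2)$ replaced by $(2J,h^{-2},0)$. Each of the $\tau/h$ intervals contributes $O(REhJ^{\beta-1/4})$.

At the smallest $h$, the remainder $f-f_h$ has norm $O(EJ^{-1/4})$, and we use $|D_L|\lesssim J^\beta$. If $\tau<J^{-1/2}$, this bound applies to $f$ itself. Summing over $h$ gives

$$\Big\|\int_Ie^{ie_1r\Omega}P_{2J}\big(D_L(\psi)f\big)dr\Big\|_2\lesssim RE\tau J^{\beta-1/4}\log J .$$

The third term of Eq. (20), applied to $e^{imx}$, obeys the same bound.

*Step 3: summing the frequency blocks.* Passing from individual modes $m$ to the operator norm costs a factor $M^{1/2}$. Since $\tau_0^{1/2}\asymp(K/(JM))^{1/4}$, we obtain

$$\begin{aligned}\|Q_KA_{D_L(u)}(I)Q_M\|&\lesssim\frac{R\log J}{(KM)^{1/4}}\Big(K^{1/2}\tau^{1/2}J^{\beta-3/4}+M^{1/2}\rho(I)\tau^{3/2}J^{\beta-1/4}\Big)\\&\asymp RJ^{\beta-1/2}\log J\,\Big((\tau\tau_0)^{1/2}+\rho(I)\tau(\tau/\tau_0)^{1/2}\Big)\\&\le RJ^{\beta-1/2}\log J\,\big(\tau^{1/2}+\rho(I)\tau\big).\end{aligned}$$

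The final bound also holds for longer dyadic intervals: cut them into pieces of length $\tau_0$ and use the second line. For $\tau<1/J$ it follows from $|D_L|\lesssim J^\beta$. Any interval is, up to a null set, a union of dyadic intervals with at most two of each length. The bound therefore holds for every $I$.

Transposition exchanges $e_1$ and $e_2$ and covers $M>K$. There are $O(\log^2J)$ blocks with $K,M\le2J$.

For the remaining frequencies, use

$$(1-P_{2J})D_LP_J=(1-P_{2J})\big((1-P_J)D_L\big)P_J .$$

By the definition of $R$, this part contributes $O(RJ^{-1/2}|I|^{1/2})$. The part with both frequencies at least $J$ contributes $O(J^{\theta-1/2}|I|)$, because of the two factors $\Omega^{-1/2}$. The transposed parts obey the same bounds. This proves Eq. (19).

*Step 4: closing the estimate.* We have $F_\ell(u)=P_\ell\sum_nin\hat U_n\sum_{L\le\ell}D_L(u)$. Apply Eq. (19) to the constant function, and sum over $L$ and $n$. This gives

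$$\rho(I)\le R'\big(1+|I|^{1/2}\rho(I)\big),$$

where $R'\ge1$ has bounded moments. Thus $\rho(I)\le2R'$ when $|I|\le(2R')^{-2}$. By subdivision, $\rho([0,1])\lesssim(R')^2$.

It follows that $\|A_{D_L(u)}(I)\|\lesssim R(R')^2L^{-\delta_0}|I|^{1/2}$. Interpolating with the trivial bound $CL^\theta|I|$, with a small weight on the latter, proves the proposition. ∎

Summing over $n$ and over scales gives, for $j=1,2$ and $L_0\le L$,

$$\big\|[W_L^{(j)}(P_Lu)]\big\|_{(p)}\lesssim1,\qquad\big\|[W_L^{(j)}(P_Lu)-W_{L_0}^{(j)}(P_{L_0}u)]\big\|_{(p)}\lesssim L_0^{-\delta}.\tag{21}$$

### 4.3 Growth of perturbations

Put $\{f\}=\sup_I|I|^{-\gamma}\|Y_f(I)\|_2$. The definitions give

$$\{P_LV\}\le[V]\lesssim\sup|V|,\qquad\{f\}\lesssim\sup_t\|f\|_{H^{-1/4}} .$$

**Lemma 5.** *Let $\mathcal L(t)$ be a convex combination of operators $P_LV(t)P_L$, with $V$ real and continuous and $[V]\le B$, where $B\ge1$. If a real trigonometric polynomial $w(t)$ solves $\ddot w+\omega^2w+\mathcal Lw=f$, then*

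$$\|w\|_*\le e^{CB^2}\big(\|w(0)\|_{H^{1/4}}+\|\dot w(0)\|_{H^{-1/4}}+\{f\}\big).$$

*The same constant works on shorter time intervals.*

*Proof.* By Eq. (16), $db=(d\mathcal A)b+i\,dY_f$. Here $\mathcal A(t)$ is a path of real-linear operators with $\gamma$-Hölder seminorm $O(B)$. Since $2\gamma>1$, Young's inequality [17] gives

$$\Big\|\int_r^t(d\mathcal A)(b-b(r))\Big\|_2\lesssim B\,|b|_\gamma\,|t-r|^{2\gamma},$$

where $|b|_\gamma$ is the Hölder seminorm of $b$.

Consider an interval starting at $r$ whose length $\tau$ makes $B\tau^\gamma$ a sufficiently small constant. The terms containing $|b|_\gamma$ can then be absorbed, which leaves $|b|_\gamma\lesssim B\|b(r)\|_2+\{f\}$. Hence $\sup\|b\|_2\le C(\|b(r)\|_2+\{f\})$ on this interval. Iterate over $O(B^{1/\gamma})\le O(B^2)$ intervals, in both time directions. ∎

## 5. Continuum limit

### 5.1 Removing the cutoff

**Proposition 6.** *Let $\nu=\delta/16$. Uniformly in $N\le\infty$,*

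$$\mathbb P\big(\|u_{N,\ell}-u_{N,\ell/2}\|_*>\ell^{-\nu}\big)\lesssim(\log\ell)^{-p}.$$

*Proof.* We may assume that $\ell$ is large. Let $u^a$ solve Eq. (11). Suppressing arguments, write

$$F_\ell-F_{\ell/2}=P_\ell(W_\ell'-W_{L_1}')-P_{\ell/2}(W_{\ell/2}'-W_{L_1}')+Q_\ell W_{L_1}',\qquad L_1\asymp\ell^{1/4}.$$

By Eq. (21), the quantity $\{(F_\ell-F_{\ell/2})(u^a)\}$ has moments $O(L_1^{-\delta}+\ell^{-1/4}L_1^\theta)=O(\ell^{-4\nu})$.

Put $h=\ell^{-3}$ and choose $L_0\asymp\ell^{\nu/2}$. Markov's inequality and a union bound show that the following hold outside an event of probability $O((\log\ell)^{-p})$:

1. $\{(F_\ell-F_{\ell/2})(u^a)\}\le\ell^{-3\nu}$ for all $a\in h\mathbb Z\cap[0,1]$.
2. $[W_L''(P_Lu^a)-W_{L_0}''(P_{L_0}u^a)]\le1$ for these $a$ and for $L=\ell/2,\ell$.
3. $[W_{L_0}''(P_{L_0}u^0)]\le(\log\ell)^{1/3}$.

The first two bounds have a power of $\ell$ to spare, which pays for the union over $a$. The third is required only at $a=0$.

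We show by induction along the grid that $\|u^a-u^0\|_*\le a\ell^{-\nu}$. If this holds at $a$, then

$$\sup|W_{L_0}''(P_{L_0}u^a)-W_{L_0}''(P_{L_0}u^0)|\lesssim L_0^{\theta+1/2}\ell^{-\nu}\lesssim\ell^{-\nu/2}.$$

By items 2 and 3, the linearization $\mathcal L$ of the force at $u^a$ satisfies Lemma 5 with $B=(\log\ell)^{1/3}+2$. For large $\ell$ we have $e^{CB^2}\le\ell^\nu$.

The difference $w=u^{a+h}-u^a$ has zero data and frequencies below $\ell$. Taylor's formula gives

$$\ddot w+\omega^2w+\mathcal Lw=-h(F_\ell-F_{\ell/2})(u^a)+f,\qquad\|f\|_2\lesssim\ell^\theta\|w\|_2(\|w\|_\infty+h).$$

Since $\|w\|_\infty\lesssim\ell^{1/2}\|w\|_2$, Lemma 5 yields

$$\|w\|_*\le\ell^\nu\big(h\ell^{-3\nu}+C\ell\|w\|_*(\|w\|_*+h)\big).$$

On any interval $[-t,t]$ where $\|w\|_*\le h$, this improves the bound to $h\ell^{-\nu}$. By continuity in $t$, the improved bound holds up to $t_0$. This completes the induction. ∎

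Summing over $\ell>M$, we obtain

$$\|u_N-u_{N,M}\|_*\lesssim M^{-\nu}\tag{22}$$

outside an event of probability $O((\log M)^{-p})$, for every $p$. For $N=\infty$, the Borel-Cantelli lemma shows that $u_{\infty,\ell}-\Phi_\infty$ converges almost surely in $\|\cdot\|_*$ for every $t_0$. Call the limit $u-\Phi_\infty$. Then Eq. (22) also holds for $u-u_{\infty,M}$.

### 5.2 From the lattice to the circle

Take $M\asymp N^{c_0}$ with $c_0>0$ small. Outside an event of probability $O(1/M)$, we have $|g_k|,|g_k'|\le M$ for $0<|k|<M$. By Duhamel's formula, the nonconstant Fourier coefficients of $y=P_Mu_{N,M}$ are then $O(M)$.

Viewed on the circle, $y$ satisfies the equation for $P_Mu_{\infty,M}$ up to the following errors.

- The squared frequencies differ by $k^2/N$.
- The variances $q_M$ differ by $O(M/N)$.
- The harmonics $|n|\ge2$ in $W_M$ carry the factor $e^{q_M/2-(n^2-1)(\sigma_N^2-q_M)/2}\lesssim M^\theta(M/N)^{3\theta}$.
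- The Fourier coefficients of the force are Riemann sums of functions with Lipschitz constant $O(M^C)$.

The total error is $O(M^CN^{-\min(1,3\theta)})$ in $L^2$. The same bound holds for $\|P_M(\Phi_N-\Phi_\infty)\|_*$, and hence for the difference of the data. Choose $c_0$ so that these quantities are $O(M^{-4})$.

By Eq. (21), $[W_M''(P_Mu_{\infty,M})]\le(\log M)^{1/3}$ outside an event of probability $O((\log M)^{-p})$. Lemma 5, applied on the circle to $w=y-P_Mu_{\infty,M}$, gives

$$\|w\|_*\lesssim M^{1/2}\big(M^{-4}+M\|w\|_*^2\big).$$

By continuity in time, $\|w\|_*\le M^{-3}$ for large $M$. The modes $|k|\ge M$ are free, so

$$\|(u_{N,M}-\Phi_N)-(u_{\infty,M}-\Phi_\infty)\|_*\lesssim M^{-3}.$$

Together with Eq. (22), this proves Eq. (8) for any $c<c_0\nu$. Dominated convergence in Eq. (4) gives $\Phi_N\to\Phi_\infty$ in $C([-t_0,t_0];H^{-r})$ almost surely. Part (i) of Theorem 2 follows.

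### 5.3 The limit equation and its equilibrium

Let $N=\infty$. Equations (12) and (14) give

$$\big\|\,\|D_L(u_{\infty,\ell}(t))\|_{H^{-1}}\big\|_{(p)}\lesssim L^{\theta-1/2}.$$

By Fatou's lemma, the same holds for $u$. Thus the series $\sum_LD_L(u(t))$ converges uniformly in $t$, and for $n=1$ it defines $:\!e^{iu(t)}\!:$.

For $\ell\ge M$, the same estimate shows that $F_\ell(u_{\infty,\ell})-W_M'(P_Mu_{\infty,\ell})$ is $O(M^{\theta-1/2})$ in $L^p(\mathbb P;H^{-1})$. Letting $\ell\to\infty$ and then $M\to\infty$ in Eq. (11) gives Eq. (9). Only the harmonics $n=\pm1$ enter $u_{\infty,\ell}$, so $u$ depends only on $\hat U_1$. This proves (ii).

Finally, let $G_\ell$ be the Gibbs density for $a=1$. Martingale convergence and Lemma 1 show that $G_\ell$ converges in $L^1(\mathbb P)$ to the density in (iii). Let $X$ be bounded and continuous on $H^{-1}\times H^{-1}$ and unchanged by $u\mapsto u+2\pi$. Invariance at finite cutoff gives

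$$\mathbb E\,G_\ell X(u_{\infty,\ell}(t),\dot u_{\infty,\ell}(t))=\mathbb E\,G_\ell X(z(0)).$$

Passing to the limit proves (iii) and completes the proof of Theorem 2. ∎

## 6. Conclusions

The long-range chain has two critical exponents. The value $s=3$ decides whether the spatial derivative is fractional. The value $s=2$ decides whether the substrate survives thermal motion in the long-wave scaling. Below it, temperature multiplies each harmonic by a Debye-Waller factor, and the limit remains deterministic.

At $s=2$ and $0<T<\pi^2$, the nonlinear dynamics takes place on the length scale $N\asymp\varepsilon^{-1/(1-T/2\pi^2)}$, in place of the zero-temperature scale $\varepsilon^{-1}$. On this scale, every smooth periodic substrate with a nonzero first harmonic gives the same sine-Hilbert equation, up to amplitude and phase.

Our results concern classical periodic chains on bounded macroscopic time intervals. They do not treat the infinite chain or the exciton model of [2]. For $T\ge\pi^2$ the renormalized force has infinite variance at a fixed time, and we leave open whether a limit exists there in a weaker, time-averaged sense.

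## 7. Appendix

### 7.1 The dispersion relation

For $1<s<3$, the quantity $|\kappa|^{1-s}\mathcal V(\kappa)$ is a Riemann sum that converges to $2\int_0^\infty y^{-s}(1-\cos y)\,dy$ as $\kappa\to0$. For $s=3$, splitting the series at $m=1/|\kappa|$ gives $\mathcal V\sim\kappa^2\log(1/|\kappa|)$. For $s>3$, dominated convergence gives $\mathcal V\sim\kappa^2\sum_m m^{2-s}$.

The function $\mathcal V$ is continuous and positive for $0<|\kappa|\le\pi$. Hence $\omega_k^2\asymp|k|^\alpha$ for $s\ne3$. For $s=3$,

$$\omega_k^2\asymp k^2\,\frac{\log(N/|k|)}{\log N}\gtrsim\frac{k^2}{\log(2|k|)} .$$

These facts give Eqs. (3) and (5). For $s=2$, the Fourier series sums to $\mathcal V(\kappa)=\pi|\kappa|-\kappa^2/2$ on $[-\pi,\pi]$, which gives Eq. (7).

### 7.2 The phonon covariance

We prove Eq. (13) for

$$\Gamma_L(t,x)=\theta\sum_{L/2\le|k|<L}\omega_k^{-2}\cos(\omega_kt)\,e^{ikx}.$$

We may assume $L<N$, since otherwise the shell is empty.

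For real $0<k\le N/2$, Eq. (7) gives $\omega''=-1/(4\omega^3)$. The curvature therefore does not degenerate anywhere in the Brillouin zone. Van der Corput's test [20, Theorem 2.2] states that if $|f''|\asymp\lambda$ on an interval of length at most $L$, then $|\sum e^{if(k)}|\lesssim L\lambda^{1/2}+\lambda^{-1/2}$.

Apply it to $f=kx\pm t\omega_k$ with $\lambda=|t|L^{-3/2}$, and sum by parts against the monotone weight $\omega_k^{-2}$. For $|t|\le1$ this gives $|\Gamma_L|\lesssim|t|^{-1/2}L^{-1/4}$. Together with $|\Gamma_L|\lesssim1$, it proves the first bound.

For the second bound, put $d=L^{-1}+|t|L^{-1/2}$, so that $d>1/N$. We have $\|\Gamma_L\|_2\lesssim L^{-1/2}$. Consecutive Fourier coefficients differ by $O(d/L)$, apart from at most four jumps of size $O(1/L)$. Thus $(1-e^{ix})\Gamma_L$ is the sum of a function with $L^2$ norm $O(dL^{-1/2})$ and a function bounded by $C/L$.

Apply Cauchy-Schwarz separately on $|x|\le d$ and $|x|>d$, and integrate the bounded part directly. The result is

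$$\|\Gamma_L(t)\|_1\lesssim d^{1/2}L^{-1/2}+L^{-1}\log L ,$$

which implies the second bound in Eq. (13).
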